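\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbf{N}}

\title{Scaling limit of random walk bridges on nonamenable groups via the regenerative property of L\'evy trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a symmetric random walk on a nonamenable group, conditioned to return to its starting point at time $n$. We assume that the return probability is $\rho^n$ times a regularly varying sequence of index $-\alpha$, with $3/2\le\alpha<2$. Without any geometric assumption on the group, we show that the self-intersections of this bridge code a metric space which converges to the stable L\'evy tree of index $1/(\alpha-1)$.

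We deduce scaling limits for the range of finitely supported walks. On every nonamenable group, a local limit theorem in $n^{-3/2}$ implies convergence to the Brownian tree for the Green metric. On relatively hyperbolic groups we obtain stable trees for the relative metric. In particular, the $3/2$-stable tree is the limit of a bridge on $\Z^3*\Z^5$.

The proof compares the sub-loops of the bridge with the excursions of a L\'evy height process above a level. Both are fresh copies of the whole, and this property identifies the limit.
\end{abstract}

\section{Introduction}

\subsection{Context}

Let $\mu$ be a symmetric probability measure on a nonamenable group. In many cases the return probabilities satisfy a local limit theorem $\mu^{*n}(e)\sim c\rho^nn^{-\alpha}$. For finitely supported aperiodic walks, $\alpha=3/2$ on hyperbolic groups \cite{Gou}, and on relatively hyperbolic groups when the walk is spectrally non-degenerate \cite{Dus2}. Other values occur. Cartwright \cite{Car} obtained $\alpha=d/2$ on $\Z^d*\Z^d$ for $d\ge5$. Dussaule, Peign\'e and Tapie \cite{DPT} found a walk on $\Z^3*\Z^5$ with $\alpha=5/3$, and one on $\Z^3*\Z^6$ with correction $n^{-3/2}(\log n)^{-1/2}$.

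These theorems count long loops but do not describe them. Chen and Miermont \cite{CM} proved that long Brownian bridges in hyperbolic space converge to the Brownian tree. They expected this to hold much more widely, and pointed to the exponent $3/2$, familiar from the enumeration of trees, as a hint of a tree structure. They left open how to prove such a limit without explicit formulas for the transition probabilities.

In this paper we address the general question behind that heuristic: \emph{does the local limit exponent by itself force a tree structure, and if so which one?}

\subsection{Informal description of the main result}

Cut the bridge at times $s$ and $t$, and let $D_n(s,t)$ be the number of intersections between the two resulting arcs. This is a pseudo-metric. Theorem~\ref{thm:main} states that, on every nonamenable group and for $3/2\le\alpha<2$, it converges after rescaling to the stable tree of index $1/(\alpha-1)$. Thus $\alpha=3/2$ gives the Brownian tree, with no curvature assumption, and $\alpha=5/3$ gives the $3/2$-stable tree, whose branch points have infinite degree.

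Theorem~\ref{thm:range} states that several natural metrics on the group become proportional to $D_n$ along the bridge. The same trees are then the limits of the range.

\subsection{Relation with previous work}

Bougerol and Jeulin \cite{BJ} showed that the radial part of the bridge converges to the Brownian excursion on rank one symmetric spaces and on regular trees. Convergence of the range in these spaces is due to Chen and Miermont \cite{CM}. For regular trees it was obtained independently by Stewart \cite{Ste}, using the self-similarity of the Brownian tree. These results rely on radial symmetry. We do not know of an earlier result for general nonamenable groups, or of one in which a bridge on a group converges to a non-Brownian L\'evy tree.

\subsection{The connection with L\'evy trees}

Our strategy comes from Lakner, Reed and Simatos \cite{LRS}. They study a non-Markovian price process whose excursions above a level are copies of one another. They show that the interaction between an excursion and its surroundings vanishes in the limit, and identify the limit by Weill's regenerative characterization of L\'evy trees \cite{Wei}. They then prove a state-space collapse: the whole order book becomes a function of the price.

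Here the price is replaced by the number of sub-loops that straddle the current time. The interaction consists of the intersections between a sub-loop and the rest of the bridge, and nonamenability makes it negligible. Since we condition on the duration, we do not apply Weill's theorem itself. We integrate the regenerative property over all levels, and this form characterizes the limit by an induction on moments.

\subsection{Organization of the paper}

Section~\ref{sec:model} states the results and the two regenerative properties. Section~\ref{sec:green} contains the estimate that uses nonamenability, and Section~\ref{sec:prelim} some preliminaries. The theorems are proved in Section~\ref{sec:proof} and discussed in Section~\ref{sec:disc}. Estimates specific to each metric are in the appendix.

\section{Model and main results}\label{sec:model}

\subsection{Model and main results}

Let $\Gamma$ be a countable nonamenable group with identity $e$, and $\mu$ a symmetric probability measure whose support generates $\Gamma$. By Kesten's theorem, convolution by $\mu$ has norm $\rho<1$ on $\ell^2(\Gamma)$. Put $q_n=\rho^{-n}\mu^{*n}$ and $a_n=q_n(e)$. We assume throughout that
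\begin{equation}\label{eq:RV}
a_n>0\text{ for large $n$, and $(a_n)$ is regularly varying of index $-\alpha$, with }\tfrac32\le\alpha<2.
\end{equation}
Define
\[
G=\sum_{k\ge0}q_k,\qquad g_n=\sum_{k\ge0}e^{-k/n}q_k,\qquad B_n=\sum_xg_n(x)^2,\qquad \nu_n=g_n^2/B_n .
\]
The function $g_n$ is positive definite, so $g_n\le G\le G(e)<\infty$. By Karamata's theorem,
\[
B_n=\sum_{k\ge0}(k+1)e^{-k/n}a_k\sim\kappa n^2a_n,\qquad \kappa=\int_0^\infty \ell^{1-\alpha}e^{-\ell}\,d\ell .
\]

The \emph{bridge} of length $n$ is the $\mu$-random walk $(X_0,\dots,X_n)$ started at $e$ and conditioned on $X_n=e$. A \emph{sub-loop} is a pair $1\le i<j\le n$ with $X_i=X_j$. It \emph{straddles} $t$ if $i\le t<j$. For integers $0\le s,t\le n$, let $H_n(t)$ be the number of sub-loops straddling $t$, and $D_n(s,t)$ the number straddling exactly one of $s$ and $t$. Then $D_n$ is a pseudo-metric and $H_n=D_n(0,\cdot)$. Let $h_n\in C[0,1]$ interpolate linearly the values $h_n(t/n)=H_n(t)/B_n$.

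Let $\gamma=1/(\alpha-1)\in(1,2]$. Let $H$ be the excursion of duration one of the height process with branching mechanism $(\lambda/\gamma)^\gamma$, see \cite{DLG}. When $\gamma=2$, this is $\sqrt8$ times the standard Brownian excursion. For a function $f$ and $s\le t$, write $d_f(s,t)=f(s)+f(t)-2\min_{[s,t]}f$. The \emph{$\gamma$-stable tree} is the quotient of $[0,1]$ by $d_H$, equipped with the image of Lebesgue measure.

\begin{theorem}\label{thm:main}
Under \eqref{eq:RV}, $h_n$ converges in distribution to $H$ in $C[0,1]$, and
\[
\max_{s\le t}\big|D_n(s,t)/B_n-d_{h_n}(s/n,t/n)\big|\longrightarrow0\quad\text{in probability.}
\]
\end{theorem}

For a left-invariant pseudo-metric $d$ on $\Gamma$, write $|x|=d(e,x)$ and $b_n=\sum_x\nu_n(x)|x|$. The \emph{Green metric} at the spectral radius is given by $|x|=\log(G(e)/G(x))$. If $\Gamma$ is hyperbolic relative to subgroups $P_1,\dots,P_N$, the \emph{relative metric} is the word metric for the union of a finite generating set and the $P_i$.

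\begin{theorem}\label{thm:range}
Assume \eqref{eq:RV}, that $\mu$ has finite support, and that one of the following holds:
\begin{enumerate}
\item[(a)] $a_n\sim cn^{-3/2}$ and $d$ is the Green metric;
\item[(b)] $\Gamma$ is non-elementary relatively hyperbolic and $d$ is the relative metric;
\item[(c)] $\Gamma$ is non-elementary relatively hyperbolic, $a_n\sim cn^{-3/2}$, and $d$ is the word metric of a finite generating set.
\end{enumerate}
Then $b_n\asymp n^2a_n$ and
\[
\max_{s,t}\big|d(X_s,X_t)/b_n-D_n(s,t)/B_n\big|\longrightarrow0\quad\text{in probability.}
\]
Consequently the range of the bridge, with the metric $d/b_n$ and the normalized occupation measure, converges in distribution to the $\gamma$-stable tree for the Gromov--Hausdorff--Prokhorov topology.
\end{theorem}

For the walks of \cite{DPT}, case (b) gives the $3/2$-stable tree at scale $n^{1/3}$ on $\Z^3*\Z^5$, and the Brownian tree at scale $(n/\log n)^{1/2}$ on $\Z^3*\Z^6$. Case (c) applies to the non-degenerate walks of \cite{Dus2}.

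\subsection{Link with L\'evy trees: detailed discussion}

Let $X'$ and $X''$ be loops based at $e$. We write $X'\oplus_iX''$ for the loop obtained by inserting the increments of $X''$ after the $i$th increment of $X'$.

\begin{lemma}\label{lem:discrete}
Let $1\le i<j\le n$ and $m=j-i$. The pair $(i,j)$ is a sub-loop with probability $a_ma_{n-m}/a_n$. Given this event, $X$ is distributed as $X'\oplus_iX''$, where $X'$ and $X''$ are independent bridges of lengths $n-m$ and $m$.
\end{lemma}

\begin{proof}
We have $X_i=X_j$ and $X_n=e$ if and only if the increments $i+1,\dots,j$ multiply to $e$ and the remaining increments also multiply to $e$. Before conditioning, these two families are independent.
\end{proof}

For the continuous analogue, extend excursions by $0$ after their duration. If $f''$ has duration $\sigma''$, its graft on $f'$ at time $s$ is
\[
(f'\oplus_sf'')(t)=f'\big(t\wedge s+(t-s-\sigma'')^+\big)+f''\big((t-s)^+\big).
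\]
Let $\N$ be the excursion measure of the height process, and $\sigma$ the duration. We use the following facts.
\begin{itemize}
\item We have $\N(1-e^{-\lambda\sigma})=\gamma\lambda^{1/\gamma}$, so $\sigma$ has density $p(\ell)=\ell^{-\alpha}/\kappa$. Given $\sigma=\ell$, the excursion is distributed as $H^\ell=\ell^{2-\alpha}H(\cdot/\ell)$, and it is positive on $(0,\ell)$ \cite{DLG}.
\item There are local times $L^a$ with $\int_0^\infty da\,dL^a_s=ds$. Given the path below level $a$, the excursions above $a$, indexed by local time, form a Poisson measure with intensity $\mathbf 1_{[0,L^a_\sigma]}(x)\,dx\,\N(df)$ \cite[Section 3]{DLG}. This is the regenerative property.
\item The variable $\max H$ has finite exponential moments \cite{DW}.
\end{itemize}

\begin{lemma}\label{lem:cont}
For $0<t_1\le t_2<1$ and measurable $\Phi\ge0$,
\begin{equation}\label{eq:R}
\E\Big[\min_{[t_1,t_2]}H\cdot\Phi(H)\Big]=\int_0^{t_1}\!ds\int_{t_2}^1\!du\;\frac{p(u-s)\,p(1-u+s)}{p(1)}\,\E\,\Phi\big(H^{1-u+s}\oplus_sH^{u-s}\big),
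\end{equation}
where the two excursions on the right are independent.
\end{lemma}

\begin{proof}
For an excursion $f$, let $\Xi_f=\int_0^\infty da\sum\delta_{(s,u)}$, the sum being over the excursion intervals $(s,u)$ of $f$ above $a$. Then
\begin{equation}\label{eq:Xi}
\Xi_f\{s<t_1,\ u>t_2\}=\min_{[t_1,t_2]}f .
\end{equation}
Adding an atom to the Poisson measure at level $a$ amounts to grafting an excursion. Mecke's formula at level $a$, integrated over $a$, therefore gives, for $\Psi\ge0$,
\begin{equation}\label{eq:mecke}
\int\N(df)\int\Xi_f(ds,du)\,\Psi(f,s,u)=\iint\N(df')\,\N(df'')\int_0^{\sigma'}\!ds\,\Psi(f'\oplus_sf'',s,s+\sigma'').
\end{equation}
Take for $\Psi$ the product of $\mathbf 1\{1<\sigma<2,\ s<t_1\sigma,\ u>t_2\sigma\}$ and of $\Phi$ evaluated at $f$ rescaled to duration one. By scaling, the two sides of \eqref{eq:mecke} are those of \eqref{eq:R} multiplied by $p(1)\int_1^2\ell^{2-2\alpha}d\ell$.
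\end{proof}

In words, biasing by the height at a given time is the same as grafting two independent copies. Lemma~\ref{lem:discrete} says this for the bridge. It does not say it for $H_n$, because $X'$ and $X''$ may intersect and so create new sub-loops. Accordingly, the proof consists of:
\begin{enumerate}
\item proving tightness;
\item showing that these intersections are negligible;
\item identifying the limit from \eqref{eq:R};
\item showing, again by regeneration, that $d$ collapses onto $D_n$.
\end{enumerate}

\section{An estimate on the Green function}\label{sec:green}

Under \eqref{eq:RV} the function $G$ is not square summable. The next result shows that it nearly is. For hyperbolic groups it follows from Gou\"ezel's bound on sums over spheres \cite{Gou}, whose proof is geometric. Here and below, $c$ and $C$ are positive constants that may change from line to line. They may depend on $\mu$, on $d$, and on the order $k$ of a moment.

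\begin{proposition}\label{prop:green}
For $0<\theta\le2$ we have $\sum_xG(x)^{2+\theta}\le C/\theta$.
\end{proposition}

\begin{proof}
Fix $1\le r<1/\rho$; constants will not depend on $r$. Let $g=\sum_kr^k\mu^{*k}\in\ell^2(\Gamma)$ and $F=g/g(e)\le1$. Since $F$ is the first passage generating function, $F(x)F(y)\le F(xy)$ and $F(s)\ge\mu(s)$. Also $1\le g(e)\le G(e)$. Choose a finite symmetric subset $S$ of the support of $\mu$ with $\mu(S)>\rho$. Multiplying the argument of $F$ by an element of $S$, on either side, changes $F$ by a bounded factor.

Fix $x$, and put $f(y)=g(y)$, $h(y)=g(y^{-1}x)$,
\[
V=\log(f/h),\qquad W(y,z)=f(y)h(z)-f(z)h(y).
\]
The function $V$ is bounded, $V(e)=-V(x)=\log(1/F(x))$, and $W(y,z)$ has the sign of $V(y)-V(z)$. The resolvent equation gives
\[
r\sum_s\mu(s)W(y,ys)=g(x)\big(\mathbf 1_{y=e}-\mathbf 1_{y=x}\big).
\]
Multiply by $V(y)$ and sum over $y$. The sums converge absolutely because $f,h\in\ell^2$. By antisymmetry of $W$,
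\begin{equation}\label{eq:flow}
\frac r2\sum_{y,s}\mu(s)\,W(y,ys)\big(V(y)-V(ys)\big)=2g(x)\log\frac1{F(x)},
\end{equation}
and all the terms on the left are nonnegative. For $s\in S$, both $f(y)h(ys)$ and $f(ys)h(y)$ are at most $Cg(x)$, and their ratio is $e^{V(y)-V(ys)}$. Hence $|W(y,ys)|\le Cg(x)|V(y)-V(ys)|$, and \eqref{eq:flow} yields
\[
\sum_y\sum_{s\in S}\mu(s)W(y,ys)^2\le CF(x)^2\log\frac1{F(x)} .
\]

Let $Z(\theta)=\sum_xF(x)^{2+\theta}$. Multiply the last display by $F(x)^\theta$ and sum over $x$. On the left use $F(x)\ge F(v)F(w)$, where $v=y^{-1}$ and $w=y^{-1}x$. This gives
\[
\sum_{s\in S}\mu(s)\sum_{v,w}F(v)^\theta F(w)^\theta\big(F(v)F(s^{-1}w)-F(s^{-1}v)F(w)\big)^2\le-CZ'(\theta).
\]
Expanding the square, the inner sum equals
\[
2Z\sum_vF(v)^\theta F(s^{-1}v)^2-2\Big(\sum_vF(v)^{1+\theta}F(s^{-1}v)\Big)^2 .
\]
Put $\phi=F^{1+\theta/2}$ and $z_s=\sum_v\phi(v)\phi(s^{-1}v)$. Then $z_s\le Z$, so this expression is at least $2Z(e^{-C\theta}Z-e^{C\theta}z_s)$. Moreover $\sum_s\mu(s)z_s=\langle\phi,\mu*\phi\rangle\le\rho Z$. Therefore
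\[
2\big(e^{-C\theta}\mu(S)-e^{C\theta}\rho\big)Z(\theta)^2\le-CZ'(\theta).
\]
Since $\mu(S)>\rho$, we get $(1/Z)'\ge c$ on some interval $(0,\theta_0)$, and so $Z(\theta)\le C/\theta$ there. As $Z$ is decreasing, the bound extends to $\theta\le2$. Letting $r\uparrow1/\rho$ finishes the proof.
\end{proof}

\section{Notation and preliminary remarks}\label{sec:prelim}

The law of the increments of the bridge is invariant under cyclic shifts. In particular, for $s\le t$, the pair $(D_n(s,t),X_s^{-1}X_t)$ has the law of $(H_n(t-s),X_{t-s})$. We call this \emph{cyclic invariance}. By Potter's bounds, $B_m/B_n\le C(m/n)^{(2-\alpha)/2}$ for $m\le n$.

For $m\ge1$ with $a_m>0$, let
\[
q^*_m=\max_{m/2\le u\le m}q_u,\qquad o_m=\frac1{a_m}\sum_{u=1}^mq_u\,q_{m-u}.
\]
Thus $o_m(x)$ is the mean number of visits to $x$ by the bridge of length $m$, and $o_m/m$ is the law of its position at a uniform time.

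\begin{lemma}\label{lem:occ}
\begin{enumerate}
\item[(i)] $\|q_m^*\|_\infty\le Ca_m$ and $\|q_m^*\|_2^2\le Ca_m$.
\item[(ii)] $\|o_m\|_2^2\le C\log(m+1)$.
\item[(iii)] For $\delta>0$, the density of $o_m/m$ with respect to $\nu_n$ is bounded in $L^2(\nu_n)$, uniformly in $\delta n\le m\le n/\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $m$ is large.

(i) We have $\|q_u\|_2^2=a_{2u}$ and $q_{u+v}\le\|q_u\|_2\|q_v\|_2$, which gives the first bound. For $u\ge m/2$ and $v=\lfloor m/4\rfloor$, the spectral theorem gives
\[
\|q_{u+2}-q_u\|_2\le\sup_{|\lambda|\le1}(1-\lambda^2)|\lambda|^{u-v}\,\|q_v\|_2\le Ca_m^{1/2}/m .
\]
The second bound follows, since $q_m^*\le q_m+q_{m+1}+\sum_{m/2\le u\le m}|q_{u+2}-q_u|$.

(ii) One of $u$ and $m-u$ is at least $m/2$, so
\begin{equation}\label{eq:o}
o_m\le\frac{2q_m^*}{a_m}\sum_{u\le m}q_u .
\end{equation}
By (i) and $q_m^*\le G$, we get $o_m\le CG\min(1,G/a_m)\le CG^{1+\theta}a_m^{-\theta}$ for $0<\theta\le1$. Take $\theta=1/\log m$, so that $a_m^{-\theta}$ is bounded, and apply Proposition~\ref{prop:green}.

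(iii) The sum in \eqref{eq:o} is at most $e^{1/\delta}g_n$. Hence
\[
\sum_x\frac{o_m(x)^2}{m^2\nu_n(x)}\le 4e^{2/\delta}\frac{B_n\|q_m^*\|_2^2}{m^2a_m^2}\le Ce^{2/\delta}\frac{B_n}{B_m}.\qedhere
\]
\end{proof}

Let $\Q_n$ be the law of a \emph{marked loop} $(X,t)$, defined as follows. Its length $\zeta$ and its mark satisfy $\Q_n(\zeta=m,t=j)=e^{-m/n}a_m/B_n$ for $0\le j\le m$. Given them, $X$ is a bridge of length $\zeta$. Under $\Q_n$, the point $X_t$ has law $\nu_n$, and $(\zeta/n,t/n)$ converges to the law with density $e^{-\ell}p(\ell)$ on $\{0<t<\ell\}$.

We show in the appendix that, in each case of Theorem~\ref{thm:range}, the following conditions hold.
\begin{enumerate}
\item[(C1)] $\sum_x\nu_n(x)|x|^k\le CB_n^k$ for every $k$.
\item[(C2)] $\sum_{|x|\le K}G(x)^2\le CK$ for $K\ge1$.
\item[(C3)] If $x,y$ are independent with law $\nu_n$, then $(|x|+|y|-|xy|)/B_n\to0$ in probability.
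\item[(C4)] Either $\alpha=3/2$, or there is $C$ such that $\Q_n(|X_t|>CH_\zeta(t)+\eta B_n)\to0$ for all $\eta>0$.
\end{enumerate}
In Section~\ref{sec:proof}, $d$ is any left-invariant pseudo-metric satisfying (C1)--(C4). The statements about $H_n$ and $D_n$ alone do not use $d$.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:range}}\label{sec:proof}

\subsection{First step: tightness}

\begin{lemma}\label{lem:tight}
For all large $k$ and all $0<\eta\le1$,
\[
\E\max_{|s-t|\le\eta n}D_n(s,t)^k\le C\eta B_n^k .
\]
The same bound holds for $d(X_s,X_t)$.
\end{lemma}

\begin{proof}
By cyclic invariance, the triangle inequality and dyadic chaining, it suffices to bound $\E H_n(m)^k$ and $\E|X_m|^k$ by $C(m/n)^2B_n^k$ for $1\le m\le n/6$.

For $H_n$ we use the usual Cauchy--Schwarz bound on intersection moments, as in \cite{LR}. Give a path of length $m$ the weight $\rho^{-m}$ times its probability. Let $A_m(z_1,\dots,z_k,x)$ be the weighted sum, over paths of length $m$ from $e$ to $x$, of the product of the numbers of visits to $z_1,\dots,z_k$. Reversing the second arc of the bridge,
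\[
\E H_n(m)^k\le\langle A_m,A_{n-m}\rangle/a_n\le\|A_m\|_2\,\|A_{n-m}\|_2/a_n .
\]
Ordering the $k$ visiting times bounds $A_m$ by a sum of $k!$ functions of equal norm, one of which is
\[
\sum_{u_0+\dots+u_k=m}q_{u_0}(z_1)\,q_{u_1}(z_1^{-1}z_2)\cdots q_{u_k}(z_k^{-1}x).
\]
Its squared norm is $\sum_{u,v}\prod_{i=0}^ka_{u_i+v_i}$, where $\sum u_i=\sum v_i=m$. Some index has $2m/(k+1)\le u_i+v_i\le2m$, and its factor is at most $CB_m/m^2$. Summing freely over the other indices gives $\|A_m\|_2^2\le CB_m^{k+1}/m^2$. Thus
\[
\E H_n(m)^k\le CB_n^k\,\frac nm\Big(\frac{B_m}{B_n}\Big)^{(k+1)/2}.
\]

For $d$, average the inequality $|X_m|\le|X_j|+d(X_m,X_j)$ over $2m<j\le3m$. By cyclic invariance,
\[
\E|X_m|^k\le\frac Cm\sum_{j\le3m}\E|X_j|^k\le\frac C{ma_n}\sum_xg_m(x)|x|^kq_n^*(x)\le CB_n^k\,\frac nm\Big(\frac{B_m}{B_n}\Big)^{k+1/2}.
\]
The last inequality uses Cauchy--Schwarz, (C1) and Lemma~\ref{lem:occ}(i). For large $k$, Potter's bound concludes in both cases.
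\end{proof}

In particular $(h_n)$ is tight, $\max h_n$ has bounded moments of all orders, and the joint moments of $h_n$ are equicontinuous functions of the times.

\subsection{Second step: a sub-loop does not interact with its surroundings}

\begin{lemma}\label{lem:graft}
Let $X'$ and $X''$ be independent bridges of lengths $m'$ and $m''$, with height functions $H'$ and $H''$. For $0\le i\le m'$, the height function $\widetilde H$ of $X'\oplus_iX''$ satisfies
\[
\E\max\big|\widetilde H-H'\oplus_iH''\big|\le C\log(m'+m''+1).
\]
If $i$ is uniform and independent of the bridges, then uniformly in $m',m''\in[\delta n,n/\delta]$,
\[
\frac1{B_n}\max_u\big(|X_i'|+|X''_u|-|X_i'X''_u|\big)\longrightarrow0\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
The times $i+1,\dots,i+m''$ of the grafted loop come from $X''$, and the other positive times come from $X'$. Sub-loops whose two endpoints come from the same bridge contribute exactly $H'\oplus_iH''$. The remaining sub-loops correspond to the pairs $(v,u)$ with $X'_v=X'_iX''_u$. By cyclic invariance their mean number is $\langle o_{m'},o_{m''}\rangle$, and Lemma~\ref{lem:occ}(ii) gives the first claim.

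If $u$ is also uniform, Lemma~\ref{lem:occ}(iii) shows that the density of $(X_i',X_u'')$ is bounded in $L^2(\nu_n\otimes\nu_n)$. By (C3), the quantity $|X_i'|+|X''_u|-|X_i'X''_u|$ is then $o(B_n)$ in probability. Between times $u$ and $v$ it changes by at most $2d(X''_u,X''_v)$. Lemma~\ref{lem:tight} thus makes the estimate uniform in $u$.
\end{proof}

\subsection{Third step: the regenerative property identifies the limit}

For $0<t_1\le t_2<1$, consider the measure
\[
\pi_n=\frac1{B_n}\sum_{1\le i\le nt_1}\ \sum_{nt_2<j\le n}\frac{a_{j-i}\,a_{n-j+i}}{a_n}\,\delta_{(i/n,\,j/n)} .
\]
At most $\min(m,n-m)$ pairs have $j-i=m$. Hence the pairs with $j-i\notin[\delta n,(1-\delta)n]$ have mass at most $CB_{\lceil\delta n\rceil}/B_n$, which tends to $C\delta^{2-\alpha}$. For the other pairs we use the uniform convergence theorem for regularly varying sequences. It follows that $\pi_n$ converges weakly to the finite measure in $(s,u)$ on the right of \eqref{eq:R}.

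We prove by induction on $k$ that
\begin{equation}\label{eq:mom}
\E\prod_{l=1}^kh_n(s_l)\longrightarrow\E\prod_{l=1}^kH(s_l)\quad\text{uniformly in }s_1,\dots,s_k\in[0,1].
\end{equation}
The case $k=0$ is trivial. By equicontinuity it suffices to treat fixed times in $(0,1)$. Take $t_1=t_2=s_1$. For $\Phi$ bounded and Lipschitz on $C[0,1]$, Lemmas~\ref{lem:discrete} and \ref{lem:graft} give
\begin{equation}\label{eq:Rn}
\E\big[h_n(s_1)\Phi(h_n)\big]=\int\pi_n(ds,du)\,\E\,\Phi(h'\oplus_sh'')+o(1).
\end{equation}
Here $h'$ and $h''$ are the height functions of independent bridges of lengths $n(1-u+s)$ and $n(u-s)$, rescaled by $n$ in time and by $B_n$ in space. We have used that $\log n=o(B_n)$.

The maxima of $h_n$, $h'$ and $h''$ have bounded moments of all orders. By truncation, \eqref{eq:Rn} therefore holds for $\Phi(f)=\prod_{l=2}^kf(s_l)$. For this $\Phi$, independence expresses the integrand as a sum of products of a joint moment of $h'$ and a joint moment of $h''$, of total order $k-1$. The integrand is bounded. By the induction hypothesis and the regular variation of $B_n$, it converges locally uniformly on $\{0<u-s<1\}$ to the continuous function $\E\,\Phi(H^{1-u+s}\oplus_sH^{u-s})$. By \eqref{eq:R}, the limit of \eqref{eq:Rn} is $\E[H(s_1)\Phi(H)]$. This proves \eqref{eq:mom}.

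Since $\max H$ has exponential moments, the finite-dimensional laws of $H$ are determined by their moments. Together with tightness, this shows that $h_n$ converges in distribution to $H$.

It remains to treat $D_n$. As in \cite{CM}, we combine a pathwise inequality with an equality of expectations. For integers $s\le t$, let $\Lambda_n(s,t)$ be the number of sub-loops straddling both $s$ and $t$. Then
\[
D_n(s,t)=H_n(s)+H_n(t)-2\Lambda_n(s,t),\qquad\Lambda_n(s,t)\le\min_{[s,t]}H_n .
\]
Take $s=\lfloor nt_1\rfloor$ and $t=\lfloor nt_2\rfloor$. The mean of $\Lambda_n(s,t)/B_n$ is the mass of $\pi_n$, which tends to $\E\min_{[t_1,t_2]}H$ by \eqref{eq:R}. The mean of $\min_{[s,t]}H_n/B_n$ has the same limit. The difference of these two variables thus tends to $0$ in $L^1$, and by Lemma~\ref{lem:tight}
\begin{equation}\label{eq:Lambda}
\frac1{B_n}\max_{s\le t}\Big|\Lambda_n(s,t)-\min_{[s,t]}H_n\Big|\longrightarrow0\quad\text{in probability.}
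\end{equation}
This completes the proof of Theorem~\ref{thm:main}.

\subsection{Fourth step: state-space collapse for marked loops}

By (C1) we have $b_n\le CB_n$. By (C2), $\nu_n(|x|\le\delta B_n)\le C\delta$ for large $n$, so $b_n\ge cB_n$. It suffices to prove Theorem~\ref{thm:range} along a further subsequence of any given subsequence. We may thus assume that $b_n/B_n\to\beta\in(0,\infty)$. By Lemma~\ref{lem:tight} we may also assume that, under $\Q_n$,
\[
\big(\zeta/n,\ t/n,\ H_\zeta(n\,\cdot)/B_n,\ |X_{n\cdot}|/B_n\big)
\]
converges in distribution to some $\omega=(\sigma,\tau,f,y)$, where the paths are linearly interpolated. By Theorem~\ref{thm:main}, $(f,\tau)$ has law $e^{-\sigma}\,\N(df)\,\mathbf 1_{\tau<\sigma}\,d\tau$. Given $(\sigma,f,y)$, the mark $\tau$ is uniform on $[0,\sigma]$.

\begin{lemma}\label{lem:collapse}
Almost surely, $y=\beta f$.
\end{lemma}

\begin{proof}
Let $L=f(\tau)$ and $Y=y(\tau)$. By (C1), $\E Y=\beta$. By \eqref{eq:Xi} and \eqref{eq:mecke}, $\E L=\N(\sigma e^{-\sigma})^2=1$.

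Summing Lemma~\ref{lem:discrete} over lengths and marks gives, for independent marked loops $(X',t')$ and $(X'',t'')$ of law $\Q_n$,
\[
\Q_n\big[H_\zeta(t)\,\Phi(X,t)\big]/B_n=\E\big[\Phi(X'\oplus_{t'}X'',\,t'+t'');\ t'\ge1,\ t''<\zeta''\big].
\]
The event on the right has probability tending to one. Taking $\Phi=1$ shows that the mean of $H_\zeta(t)/B_n$ tends to $\E L$, so these variables are uniformly integrable. With Lemma~\ref{lem:graft} we obtain in the limit
\begin{equation}\label{eq:bias}
\E[L\,\Phi(\omega)]=\E\,\Phi\big(\sigma'+\sigma'',\ \tau'+\tau'',\ f'\oplus_{\tau'}f'',\ y'\oplus_{\tau'}y''\big),
\end{equation}
where $\omega'$ and $\omega''$ are independent copies of $\omega$. This holds for bounded continuous $\Phi$, and hence for all measurable $\Phi\ge0$.

Fix $\theta\ge0$ and let $\varphi(\lambda)=\E e^{-\lambda L-\theta Y}$. By \eqref{eq:bias}, $-\varphi'=\varphi^2$. Therefore $\varphi(\lambda)=1/(\lambda+1+\chi(\theta))$, where $\chi(\theta)=1/\E e^{-\theta Y}-1$. So $L$ is exponential with mean one, and
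\[
\E\big[e^{-\theta Y}\mid L=a\big]=e^{-a\chi(\theta)}\quad\text{for almost every }a .
\]
Since $a$ can be arbitrarily small, $\chi$ is the Laplace exponent of a subordinator. Let $\Pi$ be its L\'evy measure. Then
\begin{equation}\label{eq:jump}
\mathbb P(Y\le\eta\mid L=a)\le e^{-a\Pi(\eta,\infty)}.
\end{equation}
It suffices to show that $\Pi=0$. Indeed, we then have $Y=\beta L$, and the lemma follows because $\tau$ is uniform and the paths are continuous. Under the second alternative of (C4) we have $Y\le CL$, and \eqref{eq:jump} with $a<\eta/C$ gives $\Pi=0$.

Assume now that $\alpha=3/2$, so that the local minima of $f$ are distinct. We claim that $y(s)=y(u)$ whenever $s<u$ and $d_f(s,u)=0$. Work with a Skorokhod representation. By \eqref{eq:Lambda} and \eqref{eq:Xi}, the rescaled counting measure of sub-loops converges vaguely to $\Xi_f$ on $\{s<u\}$. Since $|X_i|=|X_j|$ for every sub-loop $(i,j)$, the claim holds on the support of $\Xi_f$.

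Now let $f(s)=f(u)=\min_{[s,u]}f=a$. If $f>a$ on $(s,u)$, this interval is the limit of excursion intervals above $a'$ as $a'\downarrow a$. Otherwise $f$ has a local minimum of value $a$ inside $(s,u)$. Then neither $s$ nor $u$ is a local minimum, and $(s,u)$ is the limit of excursion intervals above $a'$ as $a'\uparrow a$. In both cases $(s,u)$ is in the support of $\Xi_f$, which proves the claim.

Thus $y$ is a continuous function on the tree coded by $f$. For $0\le a\le L$, let $\xi(a)$ be its value at the ancestor of $\tau$ at height $a$. The path $\xi$ is continuous, with $\xi(0)=0$ and $\xi(L)=Y$, and grafting concatenates such paths. By \eqref{eq:bias}, the law of $\xi$ given $L=a$ is therefore obtained by splitting $[0,a]$ at a uniform point and concatenating independent copies of $\xi$ conditioned on the two durations.

Repeat this splitting $k$ times in every piece. Given the resulting partition, the increments of $\xi$ over its intervals are independent. By \eqref{eq:jump}, they are all at most $\eta$ with probability at most $e^{-a\Pi(\eta,\infty)}$. As $k\to\infty$ the mesh tends to $0$ in probability, so this probability tends to one by continuity of $\xi$. Hence $\Pi=0$.
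\end{proof}

\subsection{Last step}

We return to bridges of length exactly $n$. For a loop $X$ of length $m$, put
\[
\Delta(X)=1\wedge\frac1{B_n}\max_u\big||X_u|-\beta H_m(u)\big|.
\]
By Lemma~\ref{lem:collapse}, $\Delta\to0$ in probability under $\Q_n$. Hence, for fixed $\delta>0$, the same holds for a bridge whose length is uniform in $[\delta n,n]$. By Lemma~\ref{lem:discrete}, with $t_1=t_2=1/2$ in the definition of $\pi_n$,
\[
\E\big[H_n(\lfloor n/2\rfloor)\,\Delta(X)\big]/B_n=\int\pi_n(ds,du)\,\E\,\Delta(X'\oplus_{ns}X'').
\]
The region $u-s\notin[\delta,1-\delta]$ contributes at most $C\delta^{2-\alpha}+o(1)$. On its complement the atoms of $\pi_n$ are $O(n^{-2})$, so $\pi_n$ is dominated by a multiple of the uniform law. There, Lemma~\ref{lem:graft} bounds $\Delta(X'\oplus_{ns}X'')$ by $\Delta(X')+\Delta(X'')$ plus a term tending to $0$ in probability. The integral therefore tends to $0$.

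Since $H(1/2)>0$ almost surely, we conclude that $\Delta(X)\to0$ in probability for the bridge of length $n$. By cyclic invariance, $(d(X_s,X_t)-\beta D_n(s,t))/B_n\to0$ in probability for any deterministic times $s=s_n$ and $t=t_n$. Lemma~\ref{lem:tight} makes this uniform in $s$ and $t$.

Finally, the parametrization by time provides a correspondence between the range and the tree coded by $h_n$, with vanishing distortion. It also provides a coupling of the two measures carried by this correspondence. Together with Theorem~\ref{thm:main}, this gives the Gromov--Hausdorff--Prokhorov convergence and proves Theorem~\ref{thm:range}.

\section{Discussion}\label{sec:disc}

Nonamenability enters Theorem~\ref{thm:main} only through Proposition~\ref{prop:green}. The lazy walk on $\Z^3$ has $\alpha=3/2$ and satisfies Lemma~\ref{lem:discrete}, but the mean number of intersections of two independent bridges is then of order $\sqrt n\asymp B_n$. The second step fails in that case. If instead $\alpha>2$, Lemma~\ref{lem:discrete} gives $\E H_n(t)\le C\sum_mma_m<\infty$, so the sub-loops do not form a large tree.

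Two points are not settled here. We have proved that $b_n\asymp n^2a_n$, but not that the ratio converges. We have also treated the word metric only in case (c). When $\alpha>3/2$, the branch points of the tree may carry part of the word distance. For the walk of \cite{DPT} on $\Z^3*\Z^5$, we conjecture that the word metric still gives the $3/2$-stable tree, but at scale $n^{1/3}\log n$.

\appendix
\section{Results on the three metrics}

We verify (C1)--(C4). Here $\mu$ has finite support. Write $g=g_n$ and $r=e^{-1/n}/\rho$. We take $n$ large enough that $r\ge1$; since $g_n$ increases with $n$, (C1) then follows for the remaining $n$. Moving the argument of $g$ by a bounded word distance changes $g$ by a bounded factor. Let $(x|y)=(|x|+|y|-d(x,y))/2$. As $\nu_n$ is invariant under inversion, (C3) says that $(x|y)/B_n\to0$ in probability.

\subsection{The Green metric}

Assume $a_n\sim cn^{-3/2}$. Then $B_n\asymp\sqrt n$, and (C4) holds.

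\begin{proof}[Proof of (C1)]
For bounded $u$ with $u(e)=0$, the resolvent equation gives
\[
\big\langle gu,\ gu-r\,(gu)*\mu\big\rangle=\frac r2\sum_{x,s}\mu(s)\,g(x)g(xs)\big(u(x)-u(xs)\big)^2 .
\]
The left side is at least $(1-e^{-1/n})\|gu\|_2^2$. Take $u=(|\cdot|\wedge M)^k$ and let $M\to\infty$. This yields
\[
\sum_xg(x)^2|x|^{2k}\le Cn\sum_xg(x)^2(1+|x|)^{2k-2},
\]
and (C1) follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of (C2) and (C3)]
If $|x|\le K$, then $G(x)^2\le CG(x)^{2+1/K}$. So (C2) follows from Proposition~\ref{prop:green}. Since $g\le G$,
\[
\E\,e^{|x|+|y|-|xy|}\le\frac{G(e)}{B_n^2}\sum_{x,y}g(x)g(y)G(xy)=\frac{G(e)}{B_n^2}\sum_{i,j,k}e^{-(i+j)/n}a_{i+j+k}\le Cn^2 .
\]
Thus $|x|+|y|-|xy|\le3\log n$ with probability tending to one, which gives (C3).
\end{proof}

The proof of (C1) applies equally to a word metric. So does (C2), because the Green metric is at most a constant times the word metric. In case (c), only (C3) remains.

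\subsection{Relatively hyperbolic groups}

Let $\hat d$ be the relative metric, and let $[x,y]$ denote a relative geodesic, viewed as a set of group elements. We say that a point is \emph{near} a set if it lies within word distance $C_0$ of it. For a suitable integer $C_0$, the following facts are known.
\begin{enumerate}
\item[(F1)] In a relative geodesic triangle, every vertex of one side is near the union of the other two sides \cite[Theorem 3.26]{Osi}.
\item[(F2)] Every vertex of $[x,y]$ is near any word geodesic from $x$ to $y$ \cite[Lemma 8.8]{Hru}.
\item[(F3)] If $z$ is on $[x,y]$, and hence also if it is near $[x,y]$, then $g(x^{-1}y)\le Cg(x^{-1}z)g(z^{-1}y)$, uniformly in $1\le r\le1/\rho$. These are the relative Ancona inequalities \cite{DG,Dus1}.
\item[(F4)] $\sum_{\hat d(e,x)=K}G(x)^2\le C$ for every $K$ \cite{Dus1}.
\end{enumerate}
For each $x$, fix a relative geodesic $[e,x]=(x_0,x_1,\dots)$.

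\begin{proof}[Proof of (C1) and (C2) in case (b)]
Condition (C2) follows from (F4). There are at least $|x|^k/k!$ nondecreasing $k$-tuples of vertices of $[e,x]$. They give distinct factorizations $x=z_0\cdots z_k$, and each satisfies $g(x)\le C\prod_ig(z_i)$ by (F3). Summing the squares gives $\sum_xg(x)^2|x|^k\le CB_n^{k+1}$.
\end{proof}

\begin{proof}[Proof of (C3) in cases (b) and (c)]
We show that $(x|y)$ is tight. Fix $K$. By (F4), the vertex $x_K$ exists with probability tending to one. By (F3), $\nu_n(x_K=z)\le CG(z)^2$, so the word length of $x_K$ is tight by (F4).

By (F3) again, $x_K$ is near $[e,y]$ with probability at most $C\sum_{\hat d(e,z)=K}G(z)^4$. This is small for large $K$, by Proposition~\ref{prop:green}. Otherwise $x_K$ is near $[x,y]$ by (F1). It is then within bounded distance of a $d$-geodesic from $x$ to $y$, using (F2) in case (c). It follows that $(x|y)\le|x_K|+C$.
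\end{proof}

\begin{proof}[Proof of (C4) in case (b)]
Under $\Q_n$ and given $X_t=x$, the two arcs from $e$ to $x$ are independent. Each is the Markov chain which steps from $z$ to $zs$ with probability $r\mu(s)g((zs)^{-1}x)/g(z^{-1}x)$ and is eventually killed at $x$. Started from $z$, this chain visits $w$ with probability
\[
v(z,w)=\frac{g(z^{-1}w)\,g(w^{-1}x)}{g(e)\,g(z^{-1}x)} .
\]
Let $\psi(z)=(z|x)$. This function is $1$-Lipschitz and $\psi(x_j)=j$. By the triangle inequality, $\psi\le\psi(z)$ on $[e,z]$ and $\psi\ge\psi(z)$ on $[z,x]$.

If $\psi(z)<j-C_0$, then (F1) shows that $x_j$ is near $[z,x]$. By (F3), $v(z,x_j)\ge c_0$ for some constant $c_0>0$.

If $\psi(z)\ge j+K$ with $K>C_0+1$, let $l=j+K-C_0-1$. Then $x_l$ is not near $[z,x]$, so it is near $[x_j,z]$ by (F1). Applying (F3) at $x_l$ to both factors in the numerator of $v$,
\[
v(z,x_j)\le Cv(z,x_l)\,G(x_j^{-1}x_l)^2\le CG(x_j^{-1}x_l)^2 .
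\]
Since $G$ vanishes at infinity, this is at most $c_0/2$ for $K$ large. Fix such a $K$, also larger than $C_0$ plus the maximal relative length of a step.

Let $T_i$ be the first time at which $\psi\ge2Ki$. For $0\le i<\lfloor|x|/2K\rfloor$, the two bounds show that, given the past at $T_i$, the chain visits $x_{(2i+1)K}$ during $[T_i,T_{i+1})$ with probability at least $c_0/2$. Each such point visited by both arcs gives a sub-loop straddling $t$. Hence $H_\zeta(t)$ stochastically dominates a binomial variable with parameters $\lfloor|x|/2K\rfloor$ and $c_0^2/4$. The law of large numbers gives (C4).
\end{proof}

\end{document}
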